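\documentclass[twoside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Scale-invariant SQG flows]{Global regularity of scale-invariant\\ surface quasi-geostrophic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper deals with the solutions of the inviscid surface quasi-geostrophic equation that are homogeneous of degree one and $m$-fold symmetric, $m\ge3$. Elgindi and Jeong reduced their evolution to a nonlocal equation on the circle, and showed that a singularity of this equation would produce a singular Lipschitz solution in the plane. We prove that no such singularity occurs: every $C^{1,\gamma}$ profile, of any size and sign, generates a global solution. For generic profiles with zero mean the gradient grows faster than linearly in time, while some profiles of class $C^\beta$, $\beta<1/2$, do break down. The proof rests on two combinations of commutators with the Hilbert transform that are sums of squares.
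\end{abstract}

\maketitle

\section{Introduction and main results}\label{int}

We consider the inviscid surface quasi-geostrophic (SQG) equation in the plane,
\begin{equation}\label{sqg}
\partial_t\theta+{\bf u}\cdot\nabla\theta=0\,,\qquad {\bf u}=\nabla^\perp\psi\,,\qquad (-\Delta)^{1/2}\psi=-\theta\,,
\end{equation}
where $\theta$ is the temperature, ${\bf u}$ the velocity and $\nabla^\perp=(-\partial_2,\partial_1)$. It was proposed in \cite{CMT} as a two-dimensional counterpart of the three-dimensional Euler equations, with $\nabla^\perp\theta$ in the role of the vorticity.

Equation \eqref{sqg} is invariant under the dilations $\theta\mapsto\rho^{-1}\theta(t,\rho\,\cdot)$. In polar coordinates $(r,x)$, the solutions which are fixed by all dilations have the form
\begin{equation}\label{ansatz}
\theta=r\,g(t,x)\,,\qquad \psi=r^2\,U(t,x)\,,\qquad x\in\T:=\R/(2\pi\mathbb Z)\,.
\end{equation}
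They are Lipschitz continuous as long as $g$ is, since $|\nabla\theta|^2=g^2+g_x^2$. Let $g$ have zero mean and be {\it $m$-fold symmetric}, that is $2\pi/m$-periodic, for an integer $m\ge3$. Then the integral giving ${\bf u}$ converges at infinity as a principal value, and \eqref{sqg} reduces to
\begin{equation}\label{eq}
g_t+2Ug_x=U_x\,g\,,\qquad g_{|t=0}=g_0\,,
\end{equation}
where the Fourier coefficients of $U$ vanish for $|k|\le2$ and
\begin{equation}\label{BS}
\widehat U(k)=-\frac{\widehat g(k)}{\nu_{|k|}}\quad\mbox{for }|k|\ge3\,,\qquad \nu_k:=\frac{k(k^2-4)}{k^2-1}\,;
\end{equation}
see \cite{EJ,CCZ}.\footnote{The symbol can be read from the function $e^{ikx}\big(r/(R+z)\big)^k\big(3z^2+3kzR+(k^2-1)R^2\big)$, $R^2=r^2+z^2$, which is harmonic for $z>0$. At $z=0$ it equals $(k^2-1)r^2e^{ikx}$ and its $z$-derivative equals $-k(k^2-4)re^{ikx}$.} The problem \eqref{eq}, \eqref{BS} makes sense for any value of the mean of $g$, and we shall not restrict it.

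This reduction is due to Elgindi and Jeong \cite{EJ}. They proved local well-posedness, and showed that a sufficiently regular profile which blows up would yield a compactly supported Lipschitz solution of \eqref{sqg} which blows up. They left open whether such a profile exists. Castro, C\'ordoba and Zheng \cite{CCZ} proved that perturbations of size $\varepsilon$ of a constant profile live for a time of order $\varepsilon^{-4}$, and constructed uniformly rotating solutions. To our knowledge global existence was not known even for all small perturbations of a constant.

If $\nu_k$ is replaced by $k$, then \eqref{eq} becomes the case $a=2$ of the model
\begin{equation}\label{osw}
\omega_t+a\,u\,\omega_x=u_x\,\omega\,,\qquad u_x=\HH[\omega]\,,
\end{equation}
of Okamoto, Sakajo and Wunsch \cite{OSW}, where $\HH$ is the Hilbert transform. The cases $a=0$ and $a=1$ go back to \cite{CLM} and \cite{DG}. Global existence for \eqref{osw} has been obtained near equilibria \cite{JSS}, for data of one sign \cite{LLR}, and for classes of odd data with one sign on half of the domain \cite{Chen,HQS1,HQS2}. Equation \eqref{eq} is not a small perturbation of \eqref{osw}. The difference $U_x-\HH[g]$ is smoother than $g$, but on the mode $k=3$ it is three fifths of $\HH[g]$, and no norm of $g$ is bounded beforehand.

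Our main result answers the question of \cite{EJ} in the negative.

\begin{theorem}\label{main}
Let $m\ge3$ and $0<\gamma<1$, and let $g_0$ be a real $m$-fold symmetric function.
\begin{itemize}
\item[(1)] If $g_0\in C^{1,\gamma}(\T)$, the problem \eqref{eq}, \eqref{BS} has a unique $m$-fold symmetric solution
\[
g\in C^1([0,\infty)\times\T)\cap L^\infty_{loc}([0,\infty);C^{1,\gamma}(\T))\,.
\]
\item[(2)] If $g_0\in C^{n,\gamma}(\T)$ with $n\ge2$, then $g\in L^\infty_{loc}([0,\infty);C^{n,\gamma}(\T))$.
\end{itemize}
\end{theorem}

Although the solutions stay regular, they generically create small scales.

\begin{theorem}\label{growth}
Let $g_0\not\equiv0$ be as in Theorem \ref{main}, with zero mean.
\begin{itemize}
\item[(1)] Along every trajectory $X(t)$ of the field $2U$ one has $\int_0^\infty|g(t,X(t))|\,dt\le C$, where $C$ is an absolute constant.
\item[(2)] If all the zeros of $g_0$ are simple, the solution \eqref{ansatz} of \eqref{sqg} satisfies
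\[
\int_0^\infty\frac{dt}{\Vert\nabla\theta(t)\Vert_{L^\infty(\R^2)}}<\infty\,.
\]
\end{itemize}
\end{theorem}

Finally, some regularity of the profile is needed in Theorem \ref{main}.

\begin{theorem}\label{rough}
Let $m\ge3$, $0<\beta<1/2$ and $g_0=-\sgn(\sin mx)|\sin mx|^\beta$. An odd $m$-fold symmetric solution $g\in C([0,T]\times\T)\cap L^\infty(0,T;C^\beta(\T))$ of \eqref{eq}, \eqref{BS}, in the Lagrangian sense \eqref{lag} below, exists for small $T$ and does not exist for large $T$.
\end{theorem}

\begin{remark}\label{limits}
Theorem \ref{main} is proved by contradiction and gives no rate for the growth of the norms. It does not cover the H\"older exponents between $1/2$ and $1$, and it says nothing on solutions of \eqref{sqg} that are not homogeneous.
\end{remark}

The method comes from the work of Morando, Secchi and Trebeschi \cite{MST} on the amplitude equation of Hunter and Thoo \cite{HT} for current-vortex sheets. They write a nonlocal quadratic term as a local one plus commutators with $\HH$, and compute the commutators on the Fourier side, where only frequencies of opposite sign interact. In \cite{MST} this computation is used to bound the commutators. Here we use it to determine their {\it sign}.

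We make this splitting twice, in the equation for $g$ and in the equation for $\kappa=g_{xx}+g$. The second choice is dictated by \eqref{BS}, which is equivalent to $U_{xxx}+4U_x=\HH[\kappa]$. In both cases the commutators add up to a sum of squares. The first sign confines a possible singularity to the trajectories on which $g$ vanishes and the stretching tends to infinity. The second one shows that, near such a trajectory, the flow has negative Schwarzian derivative up to an error coming from the data. This keeps $g$ bounded there.

Some other ideas are borrowed as well. Bauer, Kolev and Preston \cite{BKP}, extending an inequality of C\'ordoba and C\'ordoba \cite{CC}, proved that $\HH[f\,\HH[\Lambda^pf]]+f\Lambda^pf\ge0$, where $\Lambda=\HH\partial_x$. Our summation by parts follows theirs, and this inequality is used along trajectories in \cite{BKP,PW} to prove blow-up for \eqref{osw} with $a=-1/2$. Pairing a function with its Hilbert transform into a complex unknown goes back to \cite{CLM}. The control of distortion by the Schwarzian derivative is classical in one-dimensional dynamics \cite{dMvS}. Blow-up from H\"older data for \eqref{osw} was found in \cite{EJ2,Chen}, and an inverse moment like the one in the proof of Theorem \ref{rough} is used in \cite{HQS1}.

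The plan is the following. Section \ref{prel} contains the notation, the two sign properties and the local theory. In Section \ref{traj} we derive the equations along the trajectories, and in Section \ref{zero} the estimate near a zero of $g$. Theorem \ref{main} is proved in Section \ref{glob}, Theorems \ref{growth} and \ref{rough} in Section \ref{long}. The commutators are computed in Appendix \ref{appA}, and the local theory is proved in Appendix \ref{appB}.

\section{Preliminary results and basic tools}\label{prel}

\subsection{Notations}
We write $f(x)=\sum_{k\in\mathbb Z}\widehat f(k)e^{ikx}$ and abbreviate the norm of $L^\infty(\T)$ by $\Vert\cdot\Vert_\infty$. The integer $m\ge3$ and the exponent $\gamma\in(0,1)$ are fixed. Except in the proof of Theorem \ref{rough}, a {\it solution} on $[0,T]$ is a real $m$-fold symmetric function
\[
g\in C^1([0,T]\times\T)\cap L^\infty(0,T;C^{1,\gamma}(\T))
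\]
satisfying \eqref{eq}, \eqref{BS}. By interpolation and by the equation, $g\in C([0,T];C^{1,\gamma'})$ and $g_t\in C([0,T];C^{\gamma'})$ for every $\gamma'<\gamma$.

\subsection{The Hilbert transform and two quadratic forms}
The Hilbert transform is the Fourier multiplier with symbol $-i\sgn k$. It is bounded on $L^2$ and on the H\"older spaces, and $\HH^2[f]=-f+\widehat f(0)$. As in \cite{MST}, we denote the commutator with a function $a$ by
\[
[\HH\,;a]f:=\HH[af]-a\,\HH[f]\,.
\]
To an $m$-fold symmetric function $g$ we associate $U$ by \eqref{BS}, and
\[
b:=\widehat g(0)\,,\qquad V:=U_x\,,\qquad v:=\HH[g]\,,\qquad \kappa:=g_{xx}+g\,,\qquad P:=\HH[\kappa]\,.
\]
Since $\widehat V(k)=\frac{k^2-1}{k^2-4}\,\widehat v(k)$ for $|k|\ge3$, we have
\begin{equation}\label{VP}
V_{xx}+4V=P\,.
\end{equation}
The map $g\mapsto V-v$ has a summable symbol. Hence it is the convolution with a bounded function, and
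\begin{equation}\label{Vv}
\Vert V-v\Vert_\infty\le C\Vert g\Vert_\infty\,.
\end{equation}
The following two functions of $x$ are quadratic in $g-b$:
\begin{align}
\cD&:=2[\HH\,;U]g_x-[\HH\,;V](g-b)\,,\label{defD}\\
\cC&:=2[\HH\,;U]\kappa_x+3[\HH\,;V](\kappa-b)-[\HH\,;g]P\,.\label{defC}
\end{align}
Their sign is the basic tool of the paper. It is established in Appendix \ref{appA}.

\begin{lemma}\label{sign}
There is an absolute constant $C_*\ge1$ such that, at every point of $\T$,
\begin{align}
V^2+\HH[V]^2+v^2+(g-b)^2&\le C_*\,\cD\qquad\mbox{if }g\in C^{1,\gamma}(\T)\,,\label{signD}\\
V^2+\HH[V]^2+v^2+(g-b)^2&\le C_*\,\cC\qquad\mbox{if }g\in C^\infty(\T)\,.\label{signC}
\end{align}
\end{lemma}

\subsection{Local solutions}
The next statement is standard, see also \cite{EJ}. A proof is given in Appendix \ref{appB}.

\begin{proposition}\label{local}
For every $m$-fold symmetric $g_0\in C^{1,\gamma}(\T)$ there is a unique maximal solution, defined on an interval $[0,T^*)$. Its mean $b$ is constant in time. Moreover:
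\begin{itemize}
\item[(i)] if $T^*<\infty$, then $\sup_{t<T^*}\Vert g(t)\Vert_\infty=\infty$;
\item[(ii)] if $g_0\in C^{n,\gamma}$, then $g\in L^\infty_{loc}([0,T^*);C^{n,\gamma})$;
\item[(iii)] if $T<T^*$, then $g$ is the limit in $C([0,T];C^{1,\gamma'})$, for every $\gamma'<\gamma$, of $C^\infty$ solutions with mean $b$.
\end{itemize}
\end{proposition}

\section{The equations along the trajectories}\label{traj}

Given a solution, let $X(t,\alpha)$ be the flow defined by $X_t=2U(t,X)$, $X(0,\alpha)=\alpha$. We call $\alpha$ the {\it label} of the trajectory and
\[
\lambda(t,\alpha):=X_\alpha(t,\alpha)^{1/2}
\]
its {\it stretching}. A dot stands for $\partial_t+2U\partial_x$. When a function of $(t,x)$ appears next to $\lambda$, or is differentiated or integrated in $\alpha$, it is evaluated at $x=X(t,\alpha)$. We have $\dot\lambda=V\lambda$ and $\dot g=Vg$, so that
\begin{equation}\label{lag}
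g(t,X(t,\alpha))=g_0(\alpha)\,\lambda(t,\alpha)\,.
\end{equation}
Differentiation in $\alpha$ gives
\begin{equation}\label{slope}
g_x(t,X(t,\alpha))=\frac{g_0'(\alpha)}{\lambda(t,\alpha)}\qquad\mbox{whenever }g_0(\alpha)=0\,.
\end{equation}

\begin{lemma}\label{identities}
\begin{itemize}
\item[(i)] Every solution satisfies
\begin{equation}\label{eqv}
\dot v=Vv-\cD+b\,\HH[V]\,.
\end{equation}
\item[(ii)] Let the solution be smooth, and let $f$ be a smooth function with $\dot f=Vf$. Then
\begin{equation}\label{eqf}
\frac{d}{dt}\Big(\lambda^3(f_{xx}+f)\Big)=\lambda^3Pf\,.
\end{equation}
\item[(iii)] For a smooth solution, the function $\Omega:=P-i\kappa$ satisfies
\begin{equation}\label{eqO}
\dot\Omega=-(3V+ig)\,\Omega-\cC+b\,\big(g-3\HH[V]\big)\,.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) We apply $\HH$ to \eqref{eq} and commute it with $U$ and $V$:
\[
v_t+2Uv_x=Vv+[\HH\,;V]g-2[\HH\,;U]g_x\,.
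\]
Since $[\HH\,;V]b=b\,\HH[V]$, this is \eqref{eqv}.

(ii) We differentiate $f_t+2Uf_x=Vf$ twice. The terms containing $V_xf_x$ cancel, and we get $\dot{(f_{xx})}=-3Vf_{xx}+V_{xx}f$. Adding $\dot f=-3Vf+4Vf$ and using \eqref{VP}, we find
\[
(\partial_t+2U\partial_x+3V)(f_{xx}+f)=Pf\,,
\]
which is \eqref{eqf}.

(iii) For $f=g$ the last identity reads $\dot\kappa=-3V\kappa+gP$. We apply $\HH$ and use $\HH[P]=b-\kappa$:
\begin{align*}
\dot P&=-3VP+g(b-\kappa)-2[\HH\,;U]\kappa_x-3[\HH\,;V]\kappa+[\HH\,;g]P\\
&=-3VP-g\kappa-\cC+b\,\big(g-3\HH[V]\big)\,.
\end{align*}
The equations for $P$ and $\kappa$ are the real and imaginary parts of \eqref{eqO}.
\end{proof}

\section{A priori estimate near a zero of the profile}\label{zero}

We set
\begin{equation}\label{M}
M:=70\,C_*(1+|b|)^2\,,\qquad \tau_0:=1/M\le1/70\,.
\end{equation}
The purpose of this section is the following bound. Notice that $\tau_0$ depends on the solution only through its mean.

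\begin{proposition}\label{key}
Let $g_0\in C^{1,\gamma}(\T)$ be $m$-fold symmetric, with $g_0(0)=0$ and $|g_0'(0)|\le1$. There is $\alpha_0>0$, depending only on $g_0$, with the following property. If the solution exists on $[0,\tau]$, with $\tau\le\tau_0$, and $\lambda(t,0)\ge1$ on this interval, then
\[
|g(t,X(t,\alpha))|\le28\qquad\mbox{for }0\le t\le\tau\,,\ |\alpha|\le\alpha_0\,.
\]
\end{proposition}

The equation is invariant under $g(t,x)\mapsto-g(t,-x)$, so it is enough to treat $\alpha\ge0$. We shall compare $g$ with the function $\ell$ defined by
\[
\ell(t,X(t,\alpha))=\lambda(t,\alpha)\sin\alpha\,,
\]
which also satisfies $\dot\ell=V\ell$. Setting $y:=1/\lambda$, we have $\partial_x=y^2\partial_\alpha$ and
\begin{equation}\label{ellx}
\ell_x=y\cos\alpha-y_\alpha\sin\alpha\,.
\end{equation}
We also introduce
\[
\vartheta(t,\alpha):=\int_0^tg(s,X(s,\alpha))\,ds\,,\qquad \Theta(t,\alpha):=\int_0^t\ell(s,X(s,\alpha))\,e^{-i\vartheta(s,\alpha)}\,ds\,,
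\]
and, in terms of the data only,
\[
p(\alpha):=\Big[V_x+4U-ig_x\Big]_{(t,x)=(0,0)}^{(t,x)=(0,\alpha)}+\int_0^\alpha(1-ig_0)\,.
\]
The functions $y$, $\vartheta$, $\Theta$ are of class $C^1$ in $\alpha$. The function $p$ is continuous, $p(0)=0$, and for smooth data $p'=\Omega_{|t=0}+1$ by \eqref{VP}.

\subsection{An approximate concavity property}
If $P$ were nonpositive, \eqref{eqf} would make $\ell$ concave for $\alpha>0$. This is the negativity of the Schwarzian derivative mentioned in the introduction. The next lemma measures the defect.

\begin{lemma}\label{concave}
Let $0<\alpha_0\le1/2$ and $t\le\tau_0$. Let $g$ be a solution on $[0,t]$ such that
\begin{equation}\label{rot}
\int_0^t|g(s,X(s,\alpha))|\,ds<\frac\pi3\qquad\mbox{for }0\le\alpha\le\alpha_0\,.
\end{equation}
Then, at time $t$ and for $0\le\alpha\le\alpha_0$,
\begin{equation}\label{conc}
\ell_x(t,X(t,\alpha))\le y(t,0)+2\max_{[0,\alpha_0]}|p|\int_0^\alpha|(y\Theta)_\alpha|\,.
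\end{equation}
\end{lemma}

\begin{proof}
All the quantities in \eqref{rot} and \eqref{conc} converge uniformly along the approximations of Proposition \ref{local}(iii), because $V$ and $V_x$ do. We may thus assume that $g$ is smooth. Set
\[
\sigma(s):=1-Ms\in[0,1]\,,\qquad Z:=\lambda^3(\Omega+\sigma)\,.
\]
From \eqref{eqO} we get
\[
\dot Z=-igZ+\lambda^3F\,,\qquad F:=-(\cC+M)+\sigma(3V+ig)+b\,\big(g-3\HH[V]\big)\,.
\]
By \eqref{signC} and \eqref{M},
\[
|F+\cC+M|\le(1+|b|)\big(4\sqrt{C_*\cC}+|b|\big)\le\frac12\cC+9C_*(1+|b|)^2\le\frac12(\cC+M)\,.
\]
Hence $|\arg(-F)|\le\pi/6$. For $s\le t$ we have
\[
Z(s)=e^{-i\vartheta(s)}p'+\int_0^se^{-i(\vartheta(s)-\vartheta(s'))}\lambda^3F\,ds'\,,
\]
and the integrand has nonpositive real part because of \eqref{rot}. Therefore
\[
\lambda^3P\le\re Z\le\re\big(e^{-i\vartheta}p'\big)\,.
\]
We now use \eqref{eqf} with $f=\ell$. Since $\ell_{xx}+\ell=0$ at the initial time and $\ell\ge0$, we obtain
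\[
\lambda^3\ell_{xx}\le\lambda^3(\ell_{xx}+\ell)=\int_0^t\ell\,\lambda^3P\,ds\le\re(\Theta p')\,,
\]
that is $\partial_\alpha(\ell_x)=\lambda^2\ell_{xx}\le\re(y\Theta p')$. At $\alpha=0$ we have $\ell_x=y(t,0)$ and $\Theta=0$. We integrate over $[0,\alpha]$ and integrate by parts. The boundary term is estimated by means of $|y\Theta|\le\int_0^\alpha|(y\Theta)_\alpha|$, and \eqref{conc} follows.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $\omega(\alpha):=g_0(\alpha)/\sin\alpha$, so that $g=\omega\,\ell$ along the trajectories. Since $g_0\in C^{1,\gamma}$ and $g_0(0)=0$, we have $\omega'=O(\alpha^{\gamma-1})$. We can therefore choose $\alpha_0\le1/2$ such that
\begin{equation}\label{alpha0}
\max_{[0,\alpha_0]}|\omega|\le2\,,\qquad \int_0^{\alpha_0}|\omega'|\le1\,,\qquad \max_{[0,\alpha_0]}|p|\le\frac1{100}\,.
\end{equation}
We claim that
\begin{equation}\label{boot}
\ell_x\le2+\frac y2\qquad\mbox{for }0\le\alpha\le\alpha_0
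\end{equation}
at all times in $[0,\tau]$. At $t=0$ the inequality is strict. By continuity it is enough to assume \eqref{boot} on $[0,t]$ and to deduce that it is strict at time $t$.

\smallskip\noindent
{\it The estimates of $\ell$, $g$ and $\Theta$.} Since $\int_0^{\alpha_0}\lambda^2\,d\alpha\le2\pi$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{intl}
\int_0^{\alpha_0}\lambda\,d\alpha\le2\,.
\end{equation}
By \eqref{boot}, $\partial_\alpha\ell=\lambda^2\ell_x\le2\lambda^2+\lambda/2$. The positive part of $\partial_\alpha\ell$ has thus integral at most $4\pi+1\le14$. As $\ell$ is nonnegative and vanishes at $\alpha=0$, we find, at all times in $[0,t]$,
\[
0\le\ell\le14\,,\qquad \int_0^{\alpha_0}|\partial_\alpha\ell|\le28\,.
\]
Together with \eqref{alpha0}, this yields
\begin{equation}\label{g28}
|g|\le28\,,\qquad \int_0^{\alpha_0}|\partial_\alpha g|\le70\,.
\end{equation}
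Recall that $t\le1/70$. Then \eqref{rot} holds, $\int_0^{\alpha_0}|\vartheta_\alpha|\le1$, and
\begin{equation}\label{Theta}
\max_{[0,\alpha_0]}|\Theta|\le\int_0^{\alpha_0}|\Theta_\alpha|\le\frac{28+14}{70}\le1\,.
\end{equation}
Moreover $|\Theta|\le\sin\alpha\int_0^t\lambda\,ds$, so that \eqref{intl} gives
\begin{equation}\label{Theta2}
\int_0^{\alpha_0}\frac{|\Theta|}{\sin\alpha}\,d\alpha\le\frac2{70}\,.
\end{equation}

\smallskip\noindent
{\it The estimate of $y$.} From \eqref{ellx}, \eqref{boot} and $\cos\alpha\ge3/4$ we get
\[
y_\alpha\sin\alpha\ge\frac y4-2\,.
\]
In particular $|y_\alpha|\le y_\alpha+4/\sin\alpha$, and $y$ is increasing in $\alpha$ wherever $y>8$. Let us fix $\alpha\in(0,\alpha_0]$. The latter property shows that
\[
\max_{[0,\alpha]}y(t,\cdot)\le Y:=8+y(t,\alpha)\,.
\]

\smallskip\noindent
{\it Conclusion.} Integration by parts and \eqref{Theta} give $\int_0^\alpha|\Theta|\,y_\alpha\le2Y$. Using also \eqref{Theta2}, we obtain
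\[
\int_0^\alpha|(y\Theta)_\alpha|\le Y\int_0^\alpha|\Theta_\alpha|+\int_0^\alpha|\Theta|\,y_\alpha+4\int_0^\alpha\frac{|\Theta|}{\sin\alpha'}\,d\alpha'\le4Y\,.
\]
By assumption $y(t,0)\le1$. Lemma \ref{concave} and \eqref{alpha0} then yield
\[
\ell_x\le1+\frac8{100}(8+y)<2+\frac y2\,.
\]
This proves \eqref{boot} on $[0,\tau]$, and with it \eqref{g28}.\qed

\section{Global existence}\label{glob}

Throughout this section $g$ is a maximal solution, and we assume by contradiction that $T^*<\infty$. From \eqref{signD} we have
\begin{equation}\label{young}
|Vv|\le\frac14\cD+C_*v^2\,,\qquad \big|b\,\HH[V]\big|\le\frac14\cD+C_*b^2\,.
\end{equation}
Hence \eqref{eqv} implies
\begin{equation}\label{riccati}
\dot v\le C_*(v^2+b^2)\,.
\end{equation}
We say that a label $\alpha$ is {\it singular} if $v(t,X(t,\alpha))\to+\infty$ as $t\to T^*$, and {\it regular} otherwise. We set $\delta:=1/(4C_*)$.

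\subsection{The regular labels}

\begin{lemma}\label{regular}
Every regular label has a neighborhood $I$ for which there is a constant $C$ with the following property. If $\alpha\in I$, $t<T^*$ and $V(t,X(t,\alpha))\ge0$, then
\begin{equation}\label{sublin}
|g(t,X(t,\alpha))|\le C\big(1+\Vert g(t)\Vert_\infty\big)^{1/(1+\delta)}\,.
\end{equation}
\end{lemma}

\begin{proof}
There is $K_0>0$ such that, on the given trajectory, $v<K_0$ at some times $t_0$ arbitrarily close to $T^*$. By \eqref{riccati}, $v$ needs a time at least $C_*^{-1}((K_0+1)^2+b^2)^{-1}$ to pass from $K_0$ to $K_0+1$. We take $T^*-t_0$ smaller than this, and a neighborhood $I$ on which $v<K_0$ at time $t_0$. Then there is $K>0$ such that $v\le K-1$ for all the labels in $I$ and all $t<T^*$.

On these trajectories $w:=K-v\ge1$. By \eqref{eqv} and \eqref{signD},
\[
\dot w=Vw-KV+\cD-b\,\HH[V]\ge Vw+\frac12\cD-C_*(K^2+b^2)\,.
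\]
On the other hand, again by \eqref{signD},
\[
|V|\,w\le K|V|+|Vv|\le K^2+2C_*\cD\,,
\]
so that $\cD/2\ge\delta Vw-\delta K^2$. It follows that
\[
\frac d{dt}\log w\ge(1+\delta)V-C=(1+\delta)\frac d{dt}\log\lambda-C\,.
\]
As $T^*$ is finite, we get $\lambda^{1+\delta}\le Cw$. At a point where $V\ge0$, estimate \eqref{Vv} gives $w\le K+V-v\le K+C\Vert g(t)\Vert_\infty$. We conclude by \eqref{lag}.
\end{proof}

\subsection{The singular labels}

\begin{lemma}\label{singular}
If $\alpha_*$ is a singular label, then $g_0(\alpha_*)=0$ and $\lambda(t,\alpha_*)\to\infty$ as $t\to T^*$. Moreover, $g(t,X(t,\alpha))$ is bounded for $t<T^*$ and $\alpha$ in a neighborhood of $\alpha_*$.
\end{lemma}

\begin{proof}
We work on the trajectory with label $\alpha_*$, for $t$ close to $T^*$. There $v>0$ and $\cD\ge v^2/C_*\ge4C_*b^2$. By \eqref{eqv} and \eqref{young}, the positive function $h:=v/\lambda$ satisfies
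\[
\dot h\le-\frac{\cD}{2\lambda}\,.
\]
Thus $h$ is bounded, and $\lambda=v/h\to\infty$.

Suppose that $g_0(\alpha_*)\ne0$. Then $|g|\to\infty$ by \eqref{lag}, so that eventually $|g|\le2|g-b|$ and $|Vg|\le2C_*\cD$. Hence
\[
\frac d{dt}\log\lambda=V\le\frac{2C_*\cD}{|g_0(\alpha_*)|\,\lambda}\le-\frac{4C_*}{|g_0(\alpha_*)|}\,\dot h\,.
\]
Since $h>0$, this bounds $\lambda$ from above, which is a contradiction. Therefore $g_0(\alpha_*)=0$.

We now choose $t'\ge T^*-\tau_0$ such that $\lambda(t,\alpha_*)\ge\Vert g_0'\Vert_\infty$ on $[t',T^*)$. Let $t_0$ be a point where $\lambda(\cdot,\alpha_*)$ attains its minimum over $[t',T^*)$, and take $(t_0,X(t_0,\alpha_*))$ as the new origin of time and space. The new datum vanishes at the origin, and its slope there is at most $1$ in absolute value by \eqref{slope}. The new stretching of this trajectory is $\lambda(t,\alpha_*)/\lambda(t_0,\alpha_*)\ge1$.

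Proposition \ref{key} thus applies for every $\tau<T^*-t_0$, with the same $\alpha_0$. It gives $|g|\le28$ for $t_0\le t<T^*$ and for all the labels in a neighborhood of $\alpha_*$. On $[0,t_0]$ the solution is bounded by continuity.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We cover $\T$ by finitely many of the neighborhoods given by Lemmas \ref{regular} and \ref{singular}. Then \eqref{sublin} holds, with a single constant, for all $\alpha\in\T$ and $t<T^*$ such that $V(t,X(t,\alpha))\ge0$.

For $T<T^*$, let $A$ be the maximum of $|g|$ on $[0,T]\times\T$, and suppose that $A>\Vert g_0\Vert_\infty$. The maximum is attained at a positive time, on a trajectory along which $\frac d{dt}|g|=V|g|\ge0$ at that time. Hence $V\ge0$ there, and
\[
A\le C(1+A)^{1/(1+\delta)}\,.
\]
This bounds $A$ independently of $T$, in contradiction with Proposition \ref{local}(i). Therefore $T^*=\infty$, which is statement (1). Statement (2) follows from Proposition \ref{local}(ii).\qed

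\section{Large times and rough profiles}\label{long}

\subsection{Proof of Theorem \ref{growth}}
Here $b=0$. On any trajectory, \eqref{eqv}, \eqref{signD} and \eqref{lag} show that $h=v/\lambda$ satisfies
\begin{equation}\label{eqh}
\dot h=-\frac{\cD}\lambda\le-\frac\lambda{C_*}\big(h^2+g_0(\alpha)^2\big)\,.
\end{equation}
If $g_0(\alpha)=0$, statement (1) is trivial. Otherwise \eqref{eqh} gives
\[
\frac d{dt}\arctan\frac h{|g_0(\alpha)|}\le-\frac{|g|}{C_*}\,,
\]
and (1) holds with $C=\pi C_*$.

To prove (2), let $G$ be a periodic primitive of $g_0$, and let $\alpha$ be a point where $G$ attains its minimum. Then $g_0(\alpha)=0$ and
\[
h(0,\alpha)=\HH[G'](\alpha)=\frac1{4\pi}\int_\T\frac{G(\alpha)-G(x)}{\sin^2((\alpha-x)/2)}\,dx<0\,.
\]
By \eqref{eqh}, $h$ stays negative and $\frac d{dt}|h|^{-1}\le-\lambda/C_*$. Since $g_0'(\alpha)\ne0$, formula \eqref{slope} yields
\[
\int_0^\infty\frac{dt}{\Vert g_x(t)\Vert_\infty}\le\frac1{|g_0'(\alpha)|}\int_0^\infty\lambda(t,\alpha)\,dt\le\frac{C_*}{|g_0'(\alpha)\,h(0,\alpha)|}\,.
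\]
It remains to recall that $|\nabla\theta|\ge|g_x|$.\qed

\subsection{Proof of Theorem \ref{rough}}
Existence for small $T$ is shown at the end of Appendix \ref{appB}. Let $g$ be a solution on $[0,T]$ as in the statement. Then $V$ is continuous and $U$ vanishes at both ends of $J:=(0,\pi/m)$. The flow preserves $J$, and $g<0$ on $J$ by \eqref{lag}.

We first bound $U$ from below. For $x,x'\in J$,
\[
\sum_{k\in m\mathbb N}\frac{\sin kx\,\sin kx'}k=\frac1{4m}\log\Big(1+\frac{2\sin mx\,\sin mx'}{1-\cos m(x-x')}\Big)\ge\frac{\sin mx\,\sin mx'}{8m}\,.
\]
Moreover $1/\nu_k=k^{-1}\big(1+3/(k^2-4)\big)$. The Dirichlet inverse of $-\partial_x^2-4$ on $J$ preserves positivity, because $m^2>4$. Expanding $g$ in a sine series, we obtain
\begin{equation}\label{Ulow}
U(t,x)\ge\frac{\sin mx}{4\pi}\int_J|g(t,x')|\sin mx'\,dx'\,,\qquad x\in J\,.
\end{equation}
We fix $0<\varepsilon<1-2\beta$ and set $\varphi(x):=\sin^{-\varepsilon}(mx/2)\cos^2(mx/2)$, so that
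\[
m\varepsilon\,\varphi\le-\varphi'\sin mx\le2m\,\varphi\qquad\mbox{on }J\,.
\]
By \eqref{lag},
\[
E(t):=\int_J\frac{\varphi}{g^2}\,dx=\int_J\frac{\varphi(X(t,\alpha))}{g_0(\alpha)^2}\,d\alpha\,,
\]
and $E(0)<\infty$. Since $|U|\le C\sin mx$, we have $|\varphi'U|\le C\varphi$ and we may differentiate under the integral sign. Using \eqref{Ulow}, we get
\[
E'(t)=2\int_J\frac{\varphi'U}{g^2}\,dx\le-\frac{m\varepsilon}{2\pi}\,E(t)\int_J|g|\sin mx\,dx\,.
\]
H\"older's inequality gives
\[
\int_J(\varphi\sin^2mx)^{1/3}\,dx\le E(t)^{1/3}\Big(\int_J|g|\sin mx\,dx\Big)^{2/3}.
\]
Hence $E'\le-c\,E^{1/2}$, with $c=c(m,\varepsilon)>0$. As $E$ is positive, $T\le2E(0)^{1/2}/c$.\qed

\appendix

\section{Computation of the commutators}\label{appA}

This appendix contains the proof of Lemma \ref{sign}. We fix $x\in\T$ and set
\[
z_k:=\widehat U(k)e^{ikx}\,,\qquad S_n:=\sum_{k\ge n}z_k\,,\qquad \Sigma:=\sum_{k\ge3}kz_k\,,\qquad \cN:=|\Sigma|^2+\sum_{n\ge3}n|S_n|^2\,.
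\]
For $g\in C^{1,\gamma}$ we have $\sum k|z_k|<\infty$. This makes the series used for $\cD$ absolutely convergent; for $\cC$ the function $g$ is smooth.

Directly from the definitions,
\[
V=-2\im\Sigma\,,\quad \HH[V]=2\re\Sigma\,,\quad v=-2\im\sum_{k\ge3}\nu_kz_k\,,\quad g-b=-2\re\sum_{k\ge3}\nu_kz_k\,.
\]
Since $k-\nu_k=3k/(k^2-1)$ and $z_k=S_k-S_{k+1}$, the Cauchy--Schwarz inequality gives $|\sum(k-\nu_k)z_k|^2\le C\cN$. The left-hand side of \eqref{signD} and \eqref{signC} is thus at most $C\cN$. It suffices to prove
\begin{equation}\label{goal}
\cN\le\cD\,,\qquad \cN\le C\,\cC\,.
\end{equation}
Below $k\vee j$ and $k\wedge j$ denote the maximum and the minimum. We shall use the elementary identity
\begin{equation}\label{abel}
\sum_{k,j\ge3}\phi_{k\wedge j}\,\zeta_k\overline{\zeta_j}=\sum_{n\ge3}(\phi_n-\phi_{n-1})\Big|\sum_{k\ge n}\zeta_k\Big|^2\,,\qquad \phi_2:=0\,.
\end{equation}

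\begin{lemma}\label{kernel}
Let $a$, $f$ be real functions, with $\widehat f(k)=0$ for $|k|\le2$. Assume that
\[
-i\,\widehat a(k)\overline{\widehat f(j)}=B(k,j)\,\widehat U(k)\overline{\widehat U(j)}\qquad\mbox{for }k\ge j\ge3\,,
\]
with $B$ real. Then
\[
\big([\HH\,;a]f\big)(x)=2\sum_{k,j\ge3}B(k\vee j,k\wedge j)\,z_k\overline{z_j}\,.
\]
\end{lemma}

\begin{proof}
As in \cite[Appendix A]{MST},
\[
[\HH\,;a]f=-i\sum_{k,l}\big(\sgn(k+l)-\sgn l\big)\,\widehat a(k)\widehat f(l)\,e^{i(k+l)x}\,.
\]
A term can be nonzero only if $kl<0$ and $|k|\ge|l|$. For $k>0$ and $l=-j$, the difference of the signs equals $2$ if $k>j$ and $1$ if $k=j$. The terms with $k<0$ are the complex conjugates of these.
\end{proof}

Let $q_k:=k(k^2-4)=(k^2-1)\nu_k$. For $k\ge3$, the Fourier coefficients of $V$, $g$, $\kappa$, $P$ are those of $U$ multiplied by $ik$, $-\nu_k$, $q_k$, $-iq_k$ respectively. Lemma \ref{kernel} applies to our five commutators, with the following kernels:
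\[
\begin{array}{c|ccccc}
&[\HH\,;U]g_x&[\HH\,;V](g-b)&[\HH\,;U]\kappa_x&[\HH\,;V](\kappa-b)&[\HH\,;g]P\\[2pt]\hline
B(k,j)&j\nu_j&-k\nu_j&-jq_j&kq_j&-\nu_kq_j
\end{array}
\]

\smallskip\noindent
{\it The estimate of $\cD$.} By \eqref{defD}, the kernel of $\cD$ is
\[
\nu_j(k+2j)=\frac{\nu_j}j\,kj+2j\nu_j\,.
\]
The sequences
\[
\frac{\nu_n}n=1-\frac3{n^2-1}\,,\qquad n\nu_n=n^2-3-\frac3{n^2-1}
\]
vanish at $n=2$ and are increasing. The first one equals $5/8$ at $n=3$, and the increments of the second one are larger than $n$. We apply \eqref{abel} with $\zeta_k=kz_k$ and with $\zeta_k=z_k$, and find
\[
\cD\ge\frac54|\Sigma|^2+4\sum_{n\ge3}n|S_n|^2\ge\cN\,.
\]

\smallskip\noindent
{\it The estimate of $\cC$.} By \eqref{defC}, the kernel of $\cC$ is
\[
c(k,j):=q_j(3k-2j+\nu_k)\,.
\]
We regard this formula as defined for all $k,j\ge2$. A direct computation gives, for $j\ge3$,
\begin{equation}\label{miracle}
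c(j-1,j)=(j-3)(j+2)(2j^2-2j-1)=c(j,j-1)\,.
\end{equation}
Hence the symmetric kernel $\widetilde c(k,j):=c(k\vee j,k\wedge j)$ coincides with $c(k,j)$ for $k\ge j-1$, and not only for $k\ge j$. Consequently, for all $k\ge j\ge3$, the diagonal included,
\[
\widetilde c(k,j)-\widetilde c(k-1,j)-\widetilde c(k,j-1)+\widetilde c(k-1,j-1)=a_j\,d_k\,,
\]
where
\begin{align*}
a_j&:=q_j-q_{j-1}=3(j^2-j-1)\,,\\
d_k&:=3+\nu_k-\nu_{k-1}=4+\frac32\Big(\frac1{(k-1)(k-2)}+\frac1{k(k+1)}\Big)\,.
\end{align*}
Since $\widetilde c(k,2)=0$, summation gives $\widetilde c(k,j)=\sum_{l=3}^k\sum_{n=3}^ja_{l\wedge n}\,d_{l\vee n}$. We set
\[
\phi_n:=\frac{a_n}{d_n}\,,\qquad Q_n:=\sum_{k\ge n}d_kS_k\qquad(n\ge3)\,,
\]
and obtain from \eqref{abel}
\[
\cC=2\sum_{l,n\ge3}\phi_{l\wedge n}\,(d_lS_l)\,\overline{(d_nS_n)}=2\sum_{n\ge3}(\phi_n-\phi_{n-1})|Q_n|^2\,.
\]
The sequence $d_n$ is decreasing, with values in $(4,5)$. Thus $\phi_3>3$, and $\phi_n-\phi_{n-1}\ge6(n-1)/5$ for $n\ge4$. It follows that
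\[
\cC\ge\sum_{n\ge3}n|Q_n|^2\,.
\]
From $S_n=(Q_n-Q_{n+1})/d_n$ we deduce $\sum n|S_n|^2\le\cC/4$. Finally,
\[
\Sigma=2S_3+\sum_{n\ge3}S_n=2S_3+\frac14Q_3-\frac14\sum_{n\ge3}(d_n-4)S_n\,,
\]
and $d_n-4=O(n^{-2})$, so that $|\Sigma|^2\le C\,\cC$. This proves \eqref{goal} and Lemma \ref{sign}.\qed

\section{Local existence}\label{appB}

We prove here Proposition \ref{local}. The map $g\mapsto V$ is skew-adjoint, whence $\frac d{dt}\int_\T g=3\int_\T Vg=0$. It is bounded on $H^n$ and on $C^{n,\gamma}$. We set $N:=\Vert g\Vert_\infty+\Vert V\Vert_\infty$. From \eqref{Vv} and the usual logarithmic estimate for $\HH$,
\begin{equation}\label{log}
N\le C\Big(1+\Vert g\Vert_\infty\log\big(e+\Vert g\Vert_{C^{1,\gamma}}\big)\Big)\,.
\end{equation}

For a smooth solution and $n\ge0$, the function $(\partial_t+2U\partial_x)\partial_x^ng$ is a linear combination of the products $\partial_x^jV\,\partial_x^{n-j}g$, $0\le j\le n$. By interpolation, these are bounded in $L^2$ by $CN\Vert g\Vert_{H^n}$, and in $C^\gamma$ by $CN\Vert g\Vert_{C^{n,\gamma}}$. This gives the tame estimate
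\begin{equation}\label{tame}
\Vert g(t)\Vert_{\mathcal X}\le C\Vert g_0\Vert_{\mathcal X}\exp\Big(C\int_0^tN\,ds\Big)\,,\qquad \mathcal X=H^n\ \mbox{ or }\ C^{n,\gamma}\,.
\end{equation}
For smooth data, a Galerkin approximation in $H^n$ provides a smooth $m$-fold symmetric solution, which can be continued as long as $N$ is bounded. Since $N\le C\Vert g\Vert_{C^{1,\gamma}}$, it exists and is bounded in $C^{1,\gamma}$ on a time interval depending only on $\Vert g_0\Vert_{C^{1,\gamma}}$.

For two solutions $g$ and $\widetilde g$, integration by parts in the equation for the difference yields
\begin{equation}\label{diff}
\frac d{dt}\Vert\widetilde g-g\Vert_{L^2}^2\le C\big(\Vert\widetilde V\Vert_\infty+\Vert g\Vert_{C^1}\big)\Vert\widetilde g-g\Vert_{L^2}^2\,.
\end{equation}
This proves uniqueness. It also shows that the solutions $g^\varepsilon$ with mollified data converge in $L^2$, and by interpolation in $C^{1,\gamma'}$, to a local solution with datum $g_0\in C^{1,\gamma}$.

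Now let $T<T^*$. As long as $t\le T$ and $N^\varepsilon\le1+\max_{[0,T]}N$, estimates \eqref{tame} and \eqref{diff} show that $g^\varepsilon$ is bounded in $C^{1,\gamma}$ and that $g^\varepsilon-g$ tends to zero in $C^{1,\gamma'}$, uniformly in time. In particular $N^\varepsilon-N\to0$ there. By continuity, $g^\varepsilon$ exists on the whole of $[0,T]$ for small $\varepsilon$. This proves (iii).

Passing to the limit, we see that \eqref{tame} holds for $g$ with $\mathcal X=C^{n,\gamma}$, which gives (ii). If $T^*<\infty$ and $\Vert g\Vert_\infty$ is bounded, then \eqref{log}, \eqref{tame} and Gronwall's lemma bound $g$ in $C^{1,\gamma}$ up to $T^*$. The solution can then be continued, and (i) follows.

Finally, let $g_0\in C^\beta$ be odd. We use \eqref{tame} with $\mathcal X=C^\beta$, together with $N\le C\Vert g\Vert_{C^\beta}$. The solutions with odd mollified data are then bounded in $C^\beta$ on a common time interval, and the equation makes them equicontinuous in time. Along a subsequence $g^\varepsilon$ and $V^\varepsilon$ converge uniformly, and the flows converge in $C^1$. The limit is odd and satisfies \eqref{lag}, as required in Theorem \ref{rough}.

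\end{document}
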